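\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\lto}{\longrightarrow}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Sn}{Sn}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
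\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\PGO}{PGO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}

\title{Butterflies and the norm principle for spinor groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove the norm principle for the spinor group of every
  non-degenerate quadratic form of even dimension, over an arbitrary
  field. In particular it holds for extended Clifford groups, a case
  left open by Barquero and Merkurjev and by Bhaskhar, Chernousov and
  Merkurjev. The proof lifts a point defined over a quadratic extension
  to a torsor under a maximal torus, chosen so that the torsor descends to the
  ground field. For algebras with orthogonal involution in
  characteristic different from $2$, the same method gives the norm
  principle up to reduced norms. We deduce it for all isotropic
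  absolutely simple groups of classical type, and for all groups of
  classical type over $C_3$ fields and function fields of $p$-adic
  curves.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $G$ be a reductive group over a field $k$, and let
$\varphi\colon G\to C$ be a homomorphism to a commutative algebraic
group. A finite separable extension $L/k$ gives a norm map
$N_{L/k}\colon C(L)\to C(k)$, whereas $G$ has no such map. The
\emph{norm principle} for $\varphi$ is the assertion that nevertheless
\[
  N_{L/k}\bigl(\varphi(G(L))\bigr)\subseteq \varphi(G(k)).
\]
Its classical instances are the theorems of Scharlau and Knebusch on the
similarity factors and the spinor norms of a quadratic form.

Gille \cite{Gille} and Merkurjev \cite{MerNorm} proved the principle for
the points of $G(L)$ which are $R$-equivalent to the identity. Barquero
and Merkurjev \cite{BM} proved it for all points, provided the Dynkin
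diagram of $G$ has no component $D_n$ ($n\geq 4$), $E_6$ or $E_7$. In
type $D_n$ the question has remained open even for the groups attached to
a quadratic form $q$. There it amounts to the norm principle for the
extended Clifford group $\Omega(q)$, which combines similarity factors
and spinor norms into a single invariant. The theorem of Gille and
Merkurjev does not suffice, because $\PGO^+(q)$ can have non-trivial
$R$-equivalence classes \cite{MerAdj,BR}.

The closest earlier result known to us is due to Bhaskhar, Chernousov and
Merkurjev \cite{BCM}. It says that the norm principle for the groups
$\Omega(q)$ holds over a complete discretely valued field of residue
characteristic different from $2$ if it holds over all finite extensions
of the residue field. Soofiani \cite{Soofiani} obtained an analogous
statement for skew-hermitian forms over quaternion algebras. The purpose
of this paper is to settle the case of quadratic forms over every field.

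\subsection{Content of the paper}
\label{sec:content}

Let $\rho\colon H\to G$ be the simply connected cover of the derived
group of $G$, and let $Z$ be the center of $H$. Deligne
\cite[\S 2.4]{Deligne} observed that the crossed module $H\to G$ is
quasi-isomorphic to a complex of commutative groups, so that its
cohomology has norm maps. Whether these preserve the classes coming from
points of $G$ depends only on $H$. The relevant condition is that the
groups
\[
  D(F)=\ker\bigl[\HH^1(F,Z)\lto \HH^1(F,H)\bigr]
\]
satisfy
\begin{equation}
  \label{eq:NP}
  \cor_{L/k} D(L)\subseteq D(k).
\end{equation}

Our main result, Theorem~\ref{thm:main}, is that \eqref{eq:NP} holds for
$H=\Spin(q)$, where $q$ is any non-degenerate form of even dimension at
least $4$ over a field of any characteristic. For the spinor group of an
algebra with orthogonal involution $(A,\sigma)$ we prove \eqref{eq:NP}
modulo the classes of reduced norms of $A$
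(Theorem~\ref{thm:involution}). This error term disappears if $\sigma$ is
isotropic, or if the degree of $A$ is large compared to the
$u$-invariants of the finite extensions of $k$.

The method can be phrased in the language of Aldrovandi and Noohi \cite{AN2}. They
compute the effect of a weak morphism of crossed modules by lifting along
the corresponding \emph{butterfly}. In degree zero the lift of a point is
a torsor, namely a fiber of the middle group of the butterfly. Every
maximal torus $T$ of $H$ gives a butterfly from $H\to H^{\ad}$ to
$T\to T^{\ad}$, and the torsor obtained by lifting $x\in H^{\ad}$ along
it depends only on the coset $xT^{\ad}$.

We use the freedom to choose the torus after the point. If $L/k$ is
quadratic and $x\in H^{\ad}(L)$ is in general position, there is a
$k$-torus $T$ for which the coset of $x$ is defined over $k$. The lift of
$x$ then descends to a class $\eta\in\HH^1(k,T)$ which is trivial in
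$\HH^1(k,H)$, and the corestriction we need to control becomes $2\eta$.
It follows that the norm principle holds for $x$ precisely when $-\eta$
is also trivial in $\HH^1(k,H)$. For a quadratic form this is so because
a product of reflections inverts $T$.

Several ingredients are not new. The cohomological formulation goes back
to \cite{Deligne}, see also \cite{Borovoi,Gille}. The reduction to simple
groups is in \cite{BM}, and the reduction to quadratic extensions, for
quadratic forms, is in \cite{BCM}. We include proofs of the versions we
need. The inversion of tori in orthogonal groups is a form of a theorem
of Wonenburger \cite{Won}, and the explicit formula in
section~\ref{sec:explicit} is an instance of Gelfand's trick with an
anti-automorphism.

We do not settle the case of an anisotropic involution on a non-split
algebra over a general field, see Remark~\ref{rem:left}. We make no claim
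about trialitarian groups or the types $E_6$ and $E_7$; for strongly
inner forms of $E_6$ see \cite{ACP}.

\subsection{Organization of the paper}

Section~\ref{sec:recoll} collects known material on crossed modules,
norms and orthogonal groups. In section~\ref{sec:lift} we construct the
butterfly of a maximal torus and obtain a criterion for the norm
principle in a quadratic extension, valid for every simply connected
group. Section~\ref{sec:odd} passes from quadratic extensions to
arbitrary ones for spinor groups. The main theorem is proved in
section~\ref{sec:forms}, and algebras with involution are treated in
section~\ref{sec:involutions}. Section~\ref{sec:applications} draws the
consequences for reductive groups.

\subsection{Conventions and notations}

Reductive groups are connected, and ``classical type'' excludes the
trialitarian forms of $D_4$. Group schemes are regarded as fppf sheaves,
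and cohomology is fppf cohomology. Abelian cohomology groups are written
additively. The base point of a non-abelian cohomology set is denoted by
$*$, and the restriction of a class $\xi$ to an extension $F$ by $\xi_F$.
We write $k_s$ for a separable closure of $k$.

For a finite separable extension $L/k$, the corestriction $\cor_{L/k}$ is
defined on the cohomology of every bounded complex of commutative groups.
It is natural and transitive, it satisfies $\cor_{L/k}(\xi_L)=[L:k]\,\xi$,
and on points it is the norm.

If $k$ is finite, then $\HH^1(k,H)=*$ by Lang's theorem, and
\eqref{eq:NP} is trivially true. We therefore assume in all proofs from
section~\ref{sec:lift} on that $k$ is infinite.

\section{Recollections on crossed modules and norms}
\label{sec:recoll}

\subsection{Crossed modules and butterflies}
\label{sec:butterflies}

Let $G_\bullet\colon G_1\to G_0$ be a crossed module over $k$. An object
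of its gr-stack over an extension $F$ is a pair $(P,s)$, where $P$ is a
right $G_1$-torsor over $F$ and $s\colon P\to G_0$ is equivariant. The
isomorphism classes of such pairs form the group $\HH^0(F,G_\bullet)$.
There is a natural map $G_0(F)\to\HH^0(F,G_\bullet)$, whose image
consists of the pairs for which $P$ is trivial. A quasi-isomorphism of
crossed modules induces an isomorphism on $\HH^0$.

A butterfly from $K_\bullet$ to $G_\bullet$ is a commutative diagram of
groups
\[
  \xymatrix@R-1em{
    K_1\ar[dd]\ar[dr]^{\kappa} & & G_1\ar[dl]_{\imath}\ar[dd]\\
    & E\ar[dl]_{\pi}\ar[dr]^{\jmath} & \\
    K_0 & & G_0}
\]
in which $(\imath,\pi)$ is a short exact sequence, $\jmath\kappa$ is
trivial, and $\kappa$ and $\imath$ are $E$-equivariant. Here $E$ acts on
itself by conjugation, and on $K_1$ and $G_1$ through $\pi$ and $\jmath$.
Butterflies describe the morphisms between the associated gr-stacks
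\cite{AN1}. The image of $x\in K_0(F)$ under such a morphism is the
$G_1$-torsor $E_x=\pi^{-1}(x)$, together with the restriction of $\jmath$
\cite[\S 4.3]{AN2}. We call $E_x$ the \emph{lift} of $x$.

\subsection{The norm principle}

Let $H$ be a semisimple simply connected $k$-group with center $Z$, and
put $H^{\ad}=H/Z$. The connecting map
\[
  \delta\colon H^{\ad}(F)\lto \HH^1(F,Z)
\]
sends a point to the class of its preimage in $H$. It is a homomorphism,
it is trivial on the image of $H(F)$, and its image is $D(F)$. In
particular $D(F)$ is a subgroup.

\begin{definition}
  The group $H$ \emph{satisfies the norm principle} if \eqref{eq:NP}
  holds for every finite separable extension $L/k$.
\end{definition}

Call a reductive group $G$ a \emph{group of type $H$} if $H$ is the
simply connected cover of its derived group. Let $G_\bullet$ be the
crossed module $\rho\colon H\to G$, and let $Z_G$ be the center of $G$.
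The inclusion of $Z\to Z_G$ in $G_\bullet$ is a quasi-isomorphism, so
corestriction defines a map
\begin{equation}
  \label{eq:deligne}
  \HH^0(L,G_\bullet)\lto\HH^0(k,G_\bullet).
\end{equation}
The group $\HH^0(F,G_\bullet)$ contains $G(F)/\rho H(F)$.

\begin{proposition}
  \label{prop:forms}
  The following conditions are equivalent.
  \begin{enumerate}
  \item $H$ satisfies the norm principle.
  \item For all $G$ of type $H$ and all finite separable $L/k$, the map
    \eqref{eq:deligne} sends $G(L)/\rho H(L)$ into $G(k)/\rho H(k)$.
  \item For all $G$ of type $H$, the norm principle holds for every
    homomorphism $\varphi\colon G\to C$ to a commutative group.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Forgetting $s$ gives a map
  $\HH^0(F,G_\bullet)=\HH^0(F,Z\to Z_G)\to\HH^1(F,Z)$, which commutes
  with corestriction. By section~\ref{sec:butterflies}, the preimage of
  $D(F)$ under this map is $G(F)/\rho H(F)$. Hence (1) implies (2).

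  Since $\varphi\rho$ is trivial, $\varphi$ factors through a map
  $\HH^0(F,G_\bullet)\to C(F)$. This map is induced by a morphism of
  complexes from $Z\to Z_G$ to $1\to C$, so it commutes with
  corestriction. Hence (2) implies (3).

  Finally, embed $Z$ in a quasi-trivial torus $S$. Put $G=(H\times S)/Z$,
  with $Z$ embedded anti-diagonally, and let $\varphi$ be the projection
  to $C=S/Z$. Its kernel is $H$. The connecting map $C(F)\to\HH^1(F,Z)$
  commutes with norms, and is onto by Hilbert's Theorem~90. Comparing the
  extensions $Z\to S\to C$ and $H\to G\to C$ shows that the preimage of
  $D(F)$ is $\varphi(G(F))$. Hence (3) implies (1).
\end{proof}

\begin{lemma}
  \label{lem:products}
  Let $H=\prod_r R_{k_r/k}H_r$, where the extensions $k_r/k$ are finite
  separable. If each $H_r$ satisfies the norm principle over $k_r$, then
  $H$ satisfies it over $k$.
\end{lemma}

\begin{proof}
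  Write $L\otimes_k k_r=\prod_t L_{rt}$ as a product of fields. By
  Shapiro's lemma, $D_H(L)=\prod_{r,t}D_{H_r}(L_{rt})$. The $r$-th
  component of $\cor_{L/k}$ is $\sum_t\cor_{L_{rt}/k_r}$.
\end{proof}

\subsection{Spinor groups}
\label{sec:spin}

Our reference for orthogonal groups is \cite{KMRT}. We consider two
situations, with $n\geq 2$ in both.
\begin{itemize}
\item[(a)] The field $k$ is arbitrary, $(V,q)$ is a non-degenerate
  quadratic space of dimension $2n$, $A=\End(V)$, and $H=\Spin(q)$.
\item[(b)] The characteristic of $k$ is not $2$, $A$ is a central simple
  algebra of degree $2n$ with an orthogonal involution $\sigma$, and
  $H=\Spin(A,\sigma)$.
\end{itemize}
Let $\SO$ and $\GO^+$ be the groups of proper isometries and proper
similitudes. The vector representation $\chi\colon H\to\SO$ has kernel
$\mu_2$, and $H^{\ad}(F)=\GO^+(F)/F^\times$. The center of $\SO$ is
$\mu_2$, so the extension $1\to\mu_2\to Z\to\mu_2\to1$ gives an exact
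sequence
\begin{equation}
  \label{eq:center}
  F^\times\overset{\alpha}{\lto}\HH^1(F,Z)
  \overset{\nu}{\lto}F^\times/F^{\times2}.
\end{equation}
The map $\alpha$ kills squares and commutes with norms. For
$g\in\GO^+(F)$, the class $\nu\delta(g)$ is that of the multiplier of
$g$. For $g\in\SO(F)$ we have $\delta(g)=\alpha(\sn g)$, where $\sn$ is
the spinor norm. Let $\Sn(F)\subseteq F^\times$ be the group of all
representatives of spinor norms. A similitude whose multiplier is a
square is a scalar multiple of an isometry, and therefore
\begin{equation}
  \label{eq:sn}
  D(F)\cap\ker\nu=\alpha(\Sn(F)).
\end{equation}

We shall use the following known results. Here $F/k$ is a finite
separable extension.
\begin{itemize}
\item[(S1)] $N_{F/k}\Sn(F)\subseteq\Sn(k)$. In situation (a) this is
  Knebusch's norm principle \cite[\S 18]{EKM}. In situation (b) it is a
  case of the theorem of Gille and Merkurjev \cite{Gille,MerNorm}, the
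  variety $\SO$ being rational.
\item[(S2)] $N_{F/k}\Nrd(A_F^\times)\subseteq\Nrd(A^\times)$. This
  follows by embedding $A_F$ in a matrix algebra over $A$.
\item[(S3)] If $[F:k]$ is odd and $\lambda\in k^\times$ is the multiplier
  of a similitude over $F$, then it is the multiplier of a similitude
  over $k$. This is a consequence of Springer's theorem \cite[\S 18]{EKM}
  in situation (a), and of its extension to hermitian forms \cite{BL} in
  situation (b).
\item[(S4)] An improper isometry over $F$ exists if and only if $A_F$ is
  split \cite[\S 2.6]{Kneser}.
\end{itemize}

\section{Lifting points along the butterfly of a torus}
\label{sec:lift}

In this section $H$ is any semisimple simply connected $k$-group, and
$\rho\colon H\to H^{\ad}$ is the projection.

\subsection{The butterfly of a maximal torus}

Let $T$ be a maximal $k$-torus of $H$, and let $T^{\ad}=T/Z$. Form the
semi-direct product $E=H\rtimes T^{\ad}$, with multiplication
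$(h,t)(h',t')=(h\cdot{}^t h',tt')$, and consider the diagram
\begin{equation}
  \label{eq:butterfly}
  \vcenter{\xymatrix@R-1em{
    H\ar[dd]_{\rho}\ar[dr]^{\kappa} & & T\ar[dl]_{\imath}\ar[dd]^{\rho}\\
    & E\ar[dl]_{\pi}\ar[dr]^{\jmath} & \\
    H^{\ad} & & T^{\ad}}}
\end{equation}
where
\[
  \kappa(h)=(h,1),\quad \imath(\tau)=(\tau,\rho(\tau)^{-1}),\quad
  \pi(h,t)=\rho(h)t,\quad \jmath(h,t)=t^{-1}.
\]
The kernel of $\pi$ is $\imath(T)$. It is central, since
\begin{equation}
  \label{eq:action}
  (h,t)\,\imath(\tau)=(h\tau,\,t\rho(\tau)^{-1})=\imath(\tau)\,(h,t).
\end{equation}
Conjugation by $(h,t)$ acts on $\kappa(H)$ as $\rho(h)t$ does. Thus
\eqref{eq:butterfly} is a butterfly.

Let $i\colon\HH^1(F,Z)\to\HH^1(F,T)$ be induced by the inclusion, and put
\[
  \cK_T(F)=\ker\bigl[\HH^1(F,T)\lto\HH^1(F,H)\bigr].
\]
This is a subset of $\HH^1(F,T)$ containing $0$; we do not assert that it
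is a subgroup. We identify $H/T$ with $H^{\ad}/T^{\ad}$. For
$y\in(H/T)(F)$, let $P_y\subseteq H_F$ be the fiber over $y$, a
$T$-torsor under right translation.

\begin{lemma}
  \label{lem:lift}
  For every $y\in(H/T)(F)$, the class of $P_y$ lies in $\cK_T(F)$. If $y$
  is the coset of a point $x\in H^{\ad}(F)$, then $P_y$ is isomorphic to
  the lift $E_x$, and its class is $i(\delta x)$.
\end{lemma}

\begin{proof}
  The inclusion $P_y\to H_F$ is $T$-equivariant, so it trivializes the
  $H$-torsor induced by $P_y$. Now let $y=xT^{\ad}$. The projection
  $(h,t)\mapsto h$ is an isomorphism $E_x\to P_y$, and it is equivariant
  by \eqref{eq:action}. Finally $P_y$ contains the $Z$-torsor
  $\rho^{-1}(x)$, and is therefore induced from it.
\end{proof}

\subsection{Descent of the lift}

Let $L/k$ be a separable quadratic extension, with non-trivial
automorphism $\gamma$. We now choose the torus as a function of the point
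to be lifted.

\begin{proposition}
  \label{prop:descent}
  Let $\xi\in D(L)$. There exist a maximal $k$-torus $T$ of $H$ and a
  class $\eta\in\cK_T(k)$ such that $\eta_L=i(\xi)$. For any such pair,
  \begin{equation}
    \label{eq:double}
    i(\cor_{L/k}\xi)=2\eta.
  \end{equation}
\end{proposition}

\begin{proof}
  Write $\xi=\delta(x)$ with $x\in H^{\ad}(L)$, and set
  \[
    u=\gamma(x)^{-1}x\in H^{\ad}(L).
  \]
  We first arrange that $u$ is regular semisimple. Replacing $x$ by
  $\rho(h)x$, with $h\in H(L)$, does not change $\xi$. It replaces $u$ by
  the value at $(h,\gamma h)$ of the surjective morphism
  \[
    H_L\times H_L\lto H^{\ad}_L,\qquad
    (h_1,h_2)\longmapsto\gamma(x)^{-1}\rho(h_2^{-1}h_1)\,x.
  \]
  The pairs $(h,\gamma h)$ are the $k$-points of the reductive group
  $R_{L/k}H$. Since $k$ is infinite, they are Zariski dense in
  $(R_{L/k}H)_L=H_L\times H_L$ \cite[18.3]{Borel}. The regular semisimple
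  elements form a dense open subset of $H^{\ad}_L$, so a suitable $h$
  exists.

  The identity component of the centralizer of $u$ is now a maximal torus
  of $H^{\ad}_L$ containing $u$. We have
  \[
    \gamma(u)=x^{-1}\gamma(x)=u^{-1},
  \]
  so this torus is stable under $\gamma$. It descends to a maximal
  $k$-torus $T^{\ad}$ of $H^{\ad}$. Let $T$ be its preimage in $H$.

  Because $x=\gamma(x)u$ and $u\in T^{\ad}(L)$, the coset $y=xT^{\ad}$ is
  fixed by $\gamma$. Hence $y\in(H/T)(k)$. Let $\eta$ be the class of
  $P_y$. Lemma~\ref{lem:lift}, applied over $k$ and then over $L$, gives
  $\eta\in\cK_T(k)$ and $\eta_L=i(\xi)$. Applying $\cor_{L/k}$ to the
  last equality gives \eqref{eq:double}.
\end{proof}

\subsection{A criterion for quadratic extensions}

\begin{theorem}
  \label{thm:criterion}
  Let $\xi$, $T$ and $\eta$ be as in Proposition~\ref{prop:descent}. Then
  \[
    \cor_{L/k}\xi\in D(k)\quad\Longleftrightarrow\quad-\eta\in\cK_T(k).
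  \]
\end{theorem}

\begin{proof}
  Since $Z$ is central, the group $\HH^1(k,Z)$ acts on the set
  $\HH^1(k,H)$ by contracted product. The element $\zeta\cdot *$ is the
  image of $\zeta$, so the stabilizer of $*$ is $D(k)$. The map
  $f\colon\HH^1(k,T)\to\HH^1(k,H)$ is equivariant, that is,
  $f(i(\zeta)+\beta)=\zeta\cdot f(\beta)$.

  Take $\zeta=\cor_{L/k}\xi$. By \eqref{eq:double},
  \[
    \zeta\cdot f(-\eta)=f(2\eta-\eta)=f(\eta)=*.
  \]
  Thus $\zeta$ fixes $*$ if and only if $f(-\eta)=*$.
\end{proof}

\begin{corollary}
  \label{cor:invert}
  Suppose that for every maximal $k$-torus $T$ of $H$ there is a
  $k$-automorphism $\theta$ of $H$ which restricts to
  $\tau\mapsto\tau^{-1}$ on $T$. Then \eqref{eq:NP} holds for every
  separable quadratic extension $L/k$.
\end{corollary}

\begin{proof}
  The automorphism $\theta$ acts on $\HH^1(k,T)$ as $-1$, and it fixes
  the base point of $\HH^1(k,H)$. Hence $\cK_T(k)=-\cK_T(k)$.
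\end{proof}

\section{From quadratic extensions to arbitrary ones}
\label{sec:odd}

From now until section~\ref{sec:applications}, $H$ is one of the spinor
groups of section~\ref{sec:spin}. To treat our two theorems together, let
$R$ denote either of the functors
\[
  R(F)=F^{\times2}\qquad\text{or}\qquad R(F)=\Nrd(A_F^\times),
\]
and put $D_R(F)=D(F)+\alpha(R(F))$. For the first choice $D_R=D$. Both
functors $R$ are stable under norms, the second one by (S2).

\subsection{Extensions of odd degree}

\begin{lemma}
  \label{lem:odd}
  Let $F/k$ be separable of odd degree, and let $\xi\in\HH^1(k,Z)$. If
  $\xi_F\in D_R(F)$, then $\xi\in D_R(k)$.
\end{lemma}

\begin{proof}
  Let $\lambda\in k^\times$ represent $\nu(\xi)$. By hypothesis,
  $\lambda$ is the multiplier of a proper similitude $g'$ over $F$. By
  (S3) it is the multiplier of a similitude $g$ over $k$.

  We may take $g$ to be proper. Indeed, if it is improper, then
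  $g^{-1}g'$ is an improper isometry over $F$, so $A_F$ is split by (S4).
  As $A$ has exponent at most $2$, it is split as well. We can then
  multiply $g$ by an improper isometry defined over $k$.

  After subtracting $\delta(g)$ from $\xi$, we may therefore assume that
  $\nu(\xi)$ is trivial. By \eqref{eq:center} we then have $2\xi=0$. By
  \eqref{eq:sn} we have $\xi_F=\alpha(c)$ for some $c\in\Sn(F)R(F)$.
  Consequently
  \[
    \xi=[F:k]\,\xi=\cor_{F/k}(\xi_F)=\alpha(N_{F/k}c).
  \]
  This lies in $\alpha(\Sn(k)R(k))\subseteq D_R(k)$, by (S1) and (S2).
\end{proof}

\subsection{The reduction}

\begin{proposition}
  \label{prop:reduction}
  Suppose that $\cor_{F'/F}D(F')\subseteq D_R(F)$ whenever $F/k$ is finite
  separable and $F'/F$ is separable quadratic. Then
  $\cor_{L/k}D(L)\subseteq D_R(k)$ for every finite separable extension
  $L/k$.
\end{proposition}

\begin{proof}
  Since $R$ is stable under norms, the hypothesis gives
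  $\cor_{F'/F}D_R(F')\subseteq D_R(F)$. By transitivity, the same
  inclusion holds for towers of separable quadratic extensions.

  Let $F$ be the subfield of a Galois closure of $L/k$ fixed by a Sylow
  $2$-subgroup of the Galois group. Then $[F:k]$ is odd, and
  $L\otimes_kF=\prod_t L_t$, where each $L_t/F$ is such a tower, possibly
  trivial. For $\xi\in D(L)$, the base change formula for corestriction
  gives
  \[
    (\cor_{L/k}\xi)_F=\sum_t\cor_{L_t/F}(\xi_{L_t})\in D_R(F).
  \]
  Now apply Lemma~\ref{lem:odd}.
\end{proof}

\section{Quadratic forms}
\label{sec:forms}

\subsection{The main theorem}

Let $(V,q)$ be as in situation (a), with polar form $b$, and let
$H=\Spin(q)$.

\begin{lemma}
  \label{lem:reflections}
  Every maximal $k$-torus $T$ of $H$ is inverted by a $k$-automorphism
  of $H$.
\end{lemma}

\begin{proof}
  The weights of $T$ on $V\otimes k_s$ are $2n$ distinct characters,
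  forming $n$ pairs of opposite ones. The weight spaces are isotropic
  lines. Adding those of opposite weights gives an orthogonal
  decomposition
  \[
    V\otimes k_s=V_1\perp\dots\perp V_n
  \]
  into hyperbolic planes, which are permuted by the Galois group.

  As $k$ is infinite, there is a vector $v\in V$ all of whose components
  $v_r\in V_r$ satisfy $q(v_r)\neq0$. The reflection
  \[
    w_r(z)=z-\frac{b(z,v_r)}{q(v_r)}\,v_r
  \]
  exchanges the two isotropic lines of $V_r$, and is the identity on the
  other planes. This holds in characteristic $2$ as well. The reflections
  $w_r$ commute, and the Galois group permutes them because $v$ is
  rational. Hence $w=w_1\cdots w_n$ is an isometry of $q$ defined
  over~$k$.

  Conjugation by $w$ is a $k$-automorphism of $\SO$ which inverts
  $\chi(T)$. It lifts uniquely to a $k$-automorphism $\theta$ of the
  simply connected cover $H$. This lift preserves $T$ and acts as $-1$ on
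  its cocharacters, so it inverts $T$.
\end{proof}

\begin{theorem}
  \label{thm:main}
  Let $q$ be a non-degenerate quadratic form of even dimension at least
  $4$ over an arbitrary field $k$. Then $\Spin(q)$ satisfies the norm
  principle. Consequently, if $G$ is a reductive group of type $\Spin(q)$
  and $\varphi\colon G\to C$ is a homomorphism to a commutative group,
  then
  \[
    N_{L/k}\bigl(\varphi(G(L))\bigr)\subseteq\varphi(G(k))
  \]
  for every finite separable extension $L/k$.
\end{theorem}

\begin{proof}
  Lemma~\ref{lem:reflections} and Corollary~\ref{cor:invert} apply over
  every finite separable extension of $k$. They give the hypothesis of
  Proposition~\ref{prop:reduction} with $R(F)=F^{\times2}$, and the first
  assertion follows. The second follows from
  Proposition~\ref{prop:forms}.
\end{proof}

\begin{example}
  The extended Clifford group $\Omega(q)$ of \cite[\S 13]{KMRT} is of
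  type $\Spin(q)$. Theorem~\ref{thm:main} shows that the statement which
  is assumed over the residue field in \cite{BCM} is true over all fields.
\end{example}

\subsection{An explicit formula}
\label{sec:explicit}

For a quadratic extension $L/k$ the construction can be unwound into a
formula, which also gives an independent check of this case.

Let $G$ be of type $H=\Spin(q)$, and let $x\in G(L)$. As in
Proposition~\ref{prop:descent}, multiply $x$ by an element of $\rho H(L)$
so that $u=\gamma(x)^{-1}x$ is regular semisimple. This does not change
$\varphi(x)$. Then $u\in T_G(L)$ for a maximal $k$-torus $T_G$ of $G$.

Apply Lemma~\ref{lem:reflections} to $T=\rho^{-1}(T_G)$. The resulting
automorphism $\theta$ inverts $Z$, so it extends to $G=(H\times Z_G)/Z$ by
inversion on $Z_G$. The extension inverts $T_G$, and satisfies
$\varphi(\theta g)=\varphi(g)^{-1}$. Put
\begin{equation}
  z=x\cdot\theta(\gamma x)^{-1}.
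\end{equation}
From $x=\gamma(x)u$ we get $\theta(x)^{-1}=u\,\theta(\gamma x)^{-1}$.
Hence
\[
  \gamma(z)=\gamma(x)\,\theta(x)^{-1}
  =\gamma(x)\,u\,\theta(\gamma x)^{-1}=z.
\]
Thus $z\in G(k)$, and
$\varphi(z)=\varphi(x)\,\varphi(\gamma x)=N_{L/k}\varphi(x)$.

\section{Algebras with orthogonal involution}
\label{sec:involutions}

We now place ourselves in situation (b), so that $H=\Spin(A,\sigma)$. When
$A$ is not split there are no reflections, and the proof of
Lemma~\ref{lem:reflections} breaks down. The descended lift $\eta$ is
still available, and we compute the class $2\eta$ directly.

\subsection{Doubling a torsor}

\begin{proposition}
  \label{prop:doubling}
  Let $T$ be a maximal $k$-torus of $H$, and let $\eta\in\cK_T(k)$. Then
  $2\eta=i(\alpha(c))$ for some $c\in\Nrd(A^\times)$.
\end{proposition}

\begin{proof}
  Put $T_0=\chi(T)$. Its centralizer $M$ in $A$ is a $\sigma$-stable
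  \'etale algebra of dimension $2n$. It is quadratic over the subalgebra
  $M_0$ of symmetric elements, and we have an exact sequence
  \begin{equation}
    \label{eq:torus}
    1\lto T_0\lto R_{M/k}\Gm\xrightarrow{N_{M/M_0}}R_{M_0/k}\Gm\lto1.
  \end{equation}
  By Hilbert's Theorem~90, $\chi_*\eta=\partial(s)$ for some
  $s\in M_0^\times$, where $\partial$ is the connecting map of
  \eqref{eq:torus}. We show that
  \[
    c=N_{M_0/k}(s)
  \]
  has the required properties.

  First, the restriction of $\Nrd$ to $M$ is $N_{M/k}$. So
  \eqref{eq:torus} maps to the sequence
  \[
    1\lto\SL_1(A)\lto\GL_1(A)\xrightarrow{\Nrd}\Gm\lto1,
  \]
  the map on the quotients being $N_{M_0/k}$. The image of $\eta$ in
  $\HH^1(k,\SL_1(A))=k^\times/\Nrd(A^\times)$ is therefore the class of
  $c$. This image is trivial, because $T\to\SL_1(A)$ factors through $H$
  and $\eta\in\cK_T(k)$. Hence $c\in\Nrd(A^\times)$.

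  Next, the squaring map of $T$ kills $\ker\chi=\mu_2$. It thus factors
  as $\psi\circ\chi$, for a homomorphism $\psi\colon T_0\to T$. Let
  $T'=(T\times\Gm)/\mu_2$, with $\mu_2$ embedded diagonally, and define
  $m\colon T'\to\Gm$ by $m[\tau,a]=a^2$. We claim that there is a
  commutative diagram with exact rows
  \begin{equation}
    \label{eq:ladder}
    \vcenter{\xymatrix{
      1\ar[r]& T_0\ar[r]\ar[d]_{\psi}& R_{M/k}\Gm\ar[r]\ar[d]_{\Psi}&
        R_{M_0/k}\Gm\ar[r]\ar[d]^{N_{M_0/k}}&1\\
      1\ar[r]& T\ar[r]& T'\ar[r]^{m}& \Gm\ar[r]&1.}}
  \end{equation}

  We construct $\Psi$ on cocharacters over $k_s$. The lattice
  $X_*(R_{M/k}\Gm)$ has a basis $f_{\pm1},\dots,f_{\pm n}$, indexed by
  the primitive idempotents of $M\otimes k_s$, in which $\sigma$ exchanges
  $f_r$ and $f_{-r}$. The sublattice $X_*(T_0)$ has the basis
  $e_r=f_r-f_{-r}$. Inside it, the coroot lattice $X_*(T)$ consists of
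  the vectors $\sum a_re_r$ with $\sum a_r$ even. It follows that
  \[
    X_*(T')=\Bigl\{\Bigl(\sum a_re_r,\ \frac d2\Bigr):
      a_r,d\in\mathbb Z,\quad d\equiv\sum a_r \bmod 2\Bigr\},
  \]
  and that $m$ sends such an element to $d$. Define
  \[
    \Psi(f_{\pm r})=\bigl(\pm e_r,\tfrac12\bigr).
  \]
  This map is Galois equivariant, since the Galois group permutes the
  $f_{\pm r}$ and commutes with $\sigma$. It sends $e_r$ to $(2e_r,0)$,
  so it restricts to $\psi$. Moreover $m\Psi(f_{\pm r})=1$, so
  $m\Psi=N_{M/k}$. This proves the claim.

  The homomorphism $a\mapsto[1,a]$ maps the Kummer sequence of $\mu_2$ to
  the bottom row of \eqref{eq:ladder}. The connecting map of that row is
  therefore $i\circ\alpha$. We conclude that
  \[
    2\eta=\psi_*\chi_*\eta=\psi_*\partial(s)=i(\alpha(c)).\qedhere
  \]
\end{proof}

\subsection{The norm principle up to reduced norms}

\begin{theorem}
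  \label{thm:involution}
  Let $(A,\sigma)$ be a central simple algebra of degree $2n\geq4$ with
  orthogonal involution, over a field $k$ of characteristic different
  from $2$. For $H=\Spin(A,\sigma)$ and every finite separable extension
  $L/k$,
  \[
    \cor_{L/k}D(L)\subseteq D(k)+\alpha\bigl(\Nrd(A^\times)\bigr).
  \]
\end{theorem}

\begin{proof}
  By Proposition~\ref{prop:reduction}, with $R(F)=\Nrd(A_F^\times)$, we
  may assume that $L/k$ is quadratic. Let $\xi\in D(L)$.
  Propositions~\ref{prop:descent} and~\ref{prop:doubling} provide a torus
  $T$ and a reduced norm $c$ such that
  \[
    i\bigl(\cor_{L/k}\xi-\alpha(c)\bigr)=0\quad\text{in }\HH^1(k,T).
  \]
  A class which is trivial in $\HH^1(k,T)$ is trivial in $\HH^1(k,H)$.
  Hence $\cor_{L/k}\xi-\alpha(c)\in D(k)$.
\end{proof}

\begin{corollary}
  \label{cor:isotropic}
  The group $\Spin(A,\sigma)$ satisfies the norm principle in each of the
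  following cases:
  \begin{enumerate}
  \item $\sigma$ is isotropic;
  \item every quadratic form of dimension $4n$ over every finite
    separable extension of $k$ is isotropic.
  \end{enumerate}
\end{corollary}

\begin{proof}
  By Theorem~\ref{thm:involution} and \eqref{eq:sn}, it suffices to show
  that $\Nrd(A^\times)\subseteq\Sn(k)$.

  Let $K/k$ be a finite separable extension which splits $A$. Then
  $\sigma_K$ is adjoint to a quadratic form $q'$ over $K$. Every
  $c\in K^\times$ is a quotient of two non-zero values of $q'$. This is
  clear if $q'$ is isotropic, as it is in case (1). If $q'$ is
  anisotropic we are in case (2), and it follows from the isotropy of
  $q'\perp -c\,q'$. Thus $\Sn(K)=K^\times$, and (S1) gives
  $N_{K/k}(K^\times)\subseteq\Sn(k)$.

  Since $k$ is infinite, every element of $A^\times$ is a product of two
  elements with separable reduced characteristic polynomial. Such an
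  element generates an \'etale subalgebra of dimension $2n$, all of whose
  field factors $K$ split $A$. Its reduced norm is a product of norms
  from these fields, and hence lies in $\Sn(k)$.
\end{proof}

\section{Consequences for reductive groups}
\label{sec:applications}

\subsection{Groups without factors of type $E_6$ or $E_7$}

Let $k$ have characteristic different from $2$, and let $G$ be a reductive
$k$-group of type $H$. Write $H=\prod_rR_{k_r/k}H_r$, with each $H_r$
absolutely simple and simply connected. We call the $H_r$ the
\emph{factors} of $G$. A non-trialitarian factor of type $D_n$ is of the
form $\Spin(A,\sigma)$ \cite[\S 26]{KMRT}.

\begin{theorem}
  \label{thm:reductive}
  Suppose that no factor of $G$ is trialitarian or of type $E_6$ or $E_7$.
  Suppose also that one of the following conditions holds.
  \begin{enumerate}
  \item For each factor $\Spin(A,\sigma)$ of type $D_n$ with $n\geq4$,
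    either $A$ is split or $\sigma$ is isotropic.
  \item Every quadratic form of dimension $16$ over every finite
    separable extension of $k$ is isotropic.
  \end{enumerate}
  Then the norm principle holds for every homomorphism from $G$ to a
  commutative group. Moreover, for every finite separable extension $L/k$,
  the map \eqref{eq:deligne} restricts to a norm homomorphism
  \[
    G(L)/\rho H(L)\lto G(k)/\rho H(k).
  \]
\end{theorem}

\begin{proof}
  The factors of type $D_n$ with $n\geq 4$ satisfy the norm principle by
  Theorem~\ref{thm:main} and Corollary~\ref{cor:isotropic}. The other
  factors satisfy it by the theorem of Barquero and Merkurjev recalled in
  section~\ref{sec:intro}, together with Proposition~\ref{prop:forms}. We
  conclude by Lemma~\ref{lem:products} and Proposition~\ref{prop:forms}.
\end{proof}

Condition (1) covers every isotropic absolutely simple group of classical
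type, and every reductive group of the same type $H$. Condition (2) holds
for $C_3$ fields. It also holds for function fields of $p$-adic curves,
whose $u$-invariant is $8$ \cite{PS,Leep}. Over these fields the norm
principle therefore holds for all reductive groups of classical type.
$R$-equivalence on adjoint classical groups over such fields is studied in
\cite{AB}; our argument requires no $R$-triviality.

\begin{remark}
  \label{rem:left}
  Among the classical groups in characteristic different from $2$, the
  case not settled here is that of $\Spin(A,\sigma)$ with $A$ non-split
  and $\sigma$ anisotropic, over a field not covered by
  Corollary~\ref{cor:isotropic}. By Theorem~\ref{thm:involution}, any
  obstruction is represented by a reduced norm of $A$. By
  Theorem~\ref{thm:main}, it vanishes over every splitting field of $A$.
  By Theorem~\ref{thm:criterion} and Proposition~\ref{prop:reduction}, it
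  would vanish altogether if the sets $\cK_T(F)$ were stable under
  $\eta\mapsto-\eta$, for all finite separable $F/k$ and all maximal
  $F$-tori $T$. We do not know whether they are.
\end{remark}

\end{document}
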